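\documentclass[12pt,reqno]{amsart}

\usepackage{mathtools,amssymb,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}
\newcommand{\RR}{\mathbb R}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ol}[1]{\overline{#1}}

\title[Everywhere Discontinuous Stable Solutions]{Everywhere Discontinuous Stable Solutions of Semilinear Elliptic Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Classical stable solutions of $-\Delta u=f(u)$ satisfy universal H\"older estimates in dimensions $n\le9$, for every nonlinearity. For convex $f$, these estimates imply that stable solutions of finite energy are smooth. We show that the corresponding regularity theorem for general nonlinearities is false. In every dimension $n\ge3$, we construct a positive real-analytic $f$ and a stable solution $u\in H^1_0(\Omega)$ which is unbounded on every ball. This solution is a strict local minimizer of the energy in the $L^\infty$ topology. Every strictly stable classical solution is an $H^1$ limit of such solutions, with perturbed nonlinearities. We also prove two regularity results which delimit the construction. For $n=2$, every stable weak solution is classical. For $n\le9$ and $f$ bounded below by an affine function, regularity holds for solutions that are bounded below and minimize the energy under downward perturbations of arbitrary size.
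\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

Let $\Omega\subseteq\RR^n$ be open, let $f\in C^1(\RR)$, and let $F$ be a primitive of $f$. We consider the equation and the energy
\begin{equation}\label{eq:pde}
 -\Delta u=f(u)\quad\hbox{in }\Omega,
 \qquad
 E(u)=\int_\Omega\Bigl(\frac12|Du|^2-F(u)\Bigr).
\end{equation}
A \emph{weak solution} is a function $u\in H^1_{\loc}(\Omega)$ with $f(u)\in L^1_{\loc}(\Omega)$ which satisfies the equation in distributions. It is \emph{stable} if $f'(u)\in L^1_{\loc}(\Omega)$ and
\[
 \int_\Omega f'(u)\xi^2\le\int_\Omega|D\xi|^2
 \qquad\forall\,\xi\in C_c^\infty(\Omega).
\]
These are the definitions of \cite{HZZ}. Locally bounded weak solutions are classical. Hence the regularity problem for stable solutions, which is the analog of Hilbert's nineteenth problem for $E$, asks whether they are locally bounded. See \cite{Cabre,Dupaigne} for its history.

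Two restrictions are necessary. First, $u=-2\log|x|$ is a stable weak solution in $B_1$ for $f(t)=2(n-2)e^t$ when $n\ge10$. Second, the energy must be finite: Brezis and V\'azquez \cite{BV} observed that for $n\ge3$ there are singular distributional solutions, outside $H^1$, which satisfy the stability inequality.

Cabr\'e, Figalli, Ros-Oton, and Serra \cite{CFRS} proved a universal H\"older estimate for classical stable solutions when $n\le9$ and $f\ge0$. The sign condition was removed for $n\le5$ by Peng, Zhang, and Zhou \cite{PZZ}, and in the full range by Huang, Zhou, and Zou \cite[Thm.\,1.2]{HZZ}. The latter authors showed that, for $2\le n\le9$ and every locally Lipschitz $f$, each stable solution $u\in C^2(B_1)$ satisfies
\begin{equation}\label{eq:hzz}
 [u]_{C^{0,\alpha}(\ol{B_{1/2}})}\le C\|Du\|_{L^2(B_{3/4})},
\end{equation}
where $\alpha\in(0,1)$ and $C$ depend only on $n$.

The estimate \eqref{eq:hzz} is an a priori estimate: it concerns solutions already known to be smooth. To turn it into a regularity theorem, one approximates a stable weak solution by classical ones. This was done for convex nondecreasing $f$ in \cite{CFRS,PZZ}, and for all convex $f$ in \cite[Thms.\,1.5 and 1.6]{HZZ}. Thus convexity is the last structural assumption on $f$ in the interior theory, and one is led to the following question.
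\begin{quote}
\emph{Is every stable weak solution of \eqref{eq:pde} smooth when $n\le9$, whatever the smooth nonlinearity $f$?}
\end{quote}
Since \eqref{eq:hzz} does not depend on $f$, a positive answer might be expected. We show that the answer is negative in every dimension $n\ge3$, and that not even partial regularity holds. For general nonlinearities, the last regular dimension for stable weak solutions is $2$ rather than $9$.

Everywhere irregular solutions are known for variational \emph{systems}. Examples include the weakly harmonic maps of Rivi\`ere \cite{Riviere}, the nowhere $C^1$ critical points of M\"uller and \v Sver\'ak \cite{MS}, and the local minimizers of Kristensen and Taheri \cite{KT}. For scalar equations with subcritical power nonlinearities, Pacard \cite{Pacard} and Chen and Lin \cite{ChenLin} constructed distributional solutions with large singular sets, but these have infinite energy. The examples of Villegas \cite{Villegas} and of \cite[Thm.\,1.3]{HZZ} show that certain estimates fail along sequences of smooth solutions. For the partial regularity theory of stable solutions, see Figalli and Franceschini \cite{FF}. We know of no earlier unbounded stable weak solution of \eqref{eq:pde} in a dimension $n\le9$.

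\subsection{Main results}

We call a function on $\RR$ \emph{entire} if it extends holomorphically to $\mathbb C$.

\begin{theorem}\label{thm:main}
Let $n\ge3$, let $\Omega\subseteq\RR^n$ be a bounded smooth domain, and let $\theta\in(0,1)$ and $\delta>0$. There exist an entire function $f:\RR\to(0,\infty)$ and a nonnegative function $u\in H^1_0(\Omega)$ with the following properties.
\begin{enumerate}
\item[(i)] The functions $F(u)$, $f(u)$, $f'(u)$ belong to $L^1(\Omega)$, and $u$ is a stable weak solution of \eqref{eq:pde}. More precisely,
\[
 \int_\Omega f'(u)\xi^2\le\theta\int_\Omega|D\xi|^2\qquad\forall\,\xi\in C_c^\infty(\Omega).
\]
\item[(ii)] For every $\varphi\in H^1_0(\Omega)$ with $\|\varphi\|_{L^\infty}\le\delta$,
\[
 E(u+\varphi)\ge E(u)+\frac{1-\theta}2\int_\Omega|D\varphi|^2.
\]
\item[(iii)] $\esssup_Bu=+\infty$ for every ball $B\subseteq\Omega$.
\end{enumerate}
\end{theorem}

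Our second theorem shows that such solutions occur arbitrarily close to any strictly stable classical solution.

\begin{theorem}\label{thm:dense}
Let $n$ and $\Omega$ be as above, and let $f_0\in C^\infty(\RR)$. Let $v\in C^2(\ol\Omega)$ solve $-\Delta v=f_0(v)$, and assume that the first Dirichlet eigenvalue of $-\Delta-f_0'(v)$ is positive. Then for every $\varepsilon>0$ there exist $f\in C^\infty(\RR)$ and $u\in v+H^1_0(\Omega)$ such that
\begin{enumerate}
\item[(a)] $f-f_0$ is entire and positive, and $|f-f_0|+|f'-f_0'|\le\varepsilon$ on $(-\infty,1/\varepsilon]$;
\item[(b)] $u\ge v$ and $\|D(u-v)\|_{L^2(\Omega)}\le\varepsilon$;
\item[(c)] properties \textup{(i)--(iii)} of Theorem~\ref{thm:main} hold for some $\theta\in(0,1)$ and $\delta>0$.
\end{enumerate}
\end{theorem}

\begin{remark}
(a) By (iii), no representative of $u$ is continuous at any point. Thus convexity cannot be removed from \cite[Thm.\,1.6]{HZZ}.

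(b) Let $3\le n\le9$. By \eqref{eq:hzz}, there is no ball on which $u$ is a weak $H^1$ limit of classical stable solutions, whatever their nonlinearities.

(c) If one gives up analyticity, the proof also allows $f=f_0$ on $(-\infty,1/\varepsilon]$. For small $\varepsilon$, the functions $u$ and $v$ are then stable solutions of the same Dirichlet problem. This applies, for instance, to the minimal solutions of the Gelfand problem $-\Delta v=\lambda e^v$ below the extremal parameter.
\end{remark}

The next result shows that the restriction $n\ge3$ is sharp.

\begin{theorem}\label{thm:plane}
Let $n=2$ and $f\in C^1(\RR)$. Every weak solution of \eqref{eq:pde} with $f'(u)\in L^1_{\loc}(\Omega)$ belongs to $C^2(\Omega)$. In particular, every stable weak solution is classical.
\end{theorem}

Our last theorem gives a variational condition which restores regularity up to dimension $9$ without convexity.

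\begin{theorem}\label{thm:below}
Let $2\le n\le9$, and let $f\in C^1(\RR)$ satisfy $\liminf_{t\to+\infty}f(t)/t>-\infty$. Let $u\in H^1(B_1)$ be a weak solution in $B_1$ with $F(u),f(u)\in L^1(B_1)$. Assume that, for some real number $m<\essinf u$,
\begin{equation}\label{eq:below}
 E(u)\le E(u-\varphi)\qquad\hbox{for all }\varphi\in H^1_0(B_1)\cap L^\infty(B_1)\hbox{ with }0\le\varphi\le u-m.
\end{equation}
Then $u\in C^2(B_1)$, and $u$ is stable and satisfies \eqref{eq:hzz}.
\end{theorem}

\begin{remark}
(a) If $f$ is convex, then $f'\le f'(u)$ on $[u-\varphi,u]$, so stability implies \eqref{eq:below} by Taylor's formula. In particular, $u=-2\log|x|$ shows that Theorem~\ref{thm:below} fails for $n\ge10$.

(b) The solution in Theorem~\ref{thm:main} satisfies \eqref{eq:below} for all $\varphi$ with $\|\varphi\|_{L^\infty}\le\delta$, and $\delta$ can be prescribed as large as we wish. So no fixed bound on the size of $\varphi$ can be allowed in \eqref{eq:below}.

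(c) Our nonlinearities are not monotone, and the construction uses this in an essential way. We do not know whether stable weak solutions are smooth for $3\le n\le9$ when $f$ is nondecreasing but not convex.
\end{remark}

\subsection{Strategy of the proofs}

We build $u$ and $f$ together, by an iteration in the spirit of Nash \cite{Nash}. At each stage we have a strict supersolution $v$ of an equation $-\Delta v=g(v)$, with defect $\mu=-\Delta v-g(v)>0$, and $v$ satisfies a strict stability inequality.

We add to $v$ a cloud of spikes of radius $r\ll1$, all of which reach a common level $T>\max v$. Their number is of order $r^{2-n}$, which is the critical scaling in the homogenization of perforated domains \cite{CM}. At the same time we add to $g$ a bump of height of order $r^{-2}$ near the level $T$. Only the tops of the spikes feel this bump, and it absorbs a definite part of the defect.

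The main obstacle is stability. The derivative of the bump produces a potential of order $r^{-2}$ on each spike. Such potentials are small in the sense of forms only by a fixed factor, and they could accumulate over infinitely many stages. We give each spike an almost flat top, and place this top where the bump is \emph{decreasing}. The potential then has negative mean on each spike, so it can only affect test functions that oscillate on the scale $r$. These are invisible to the potentials of the earlier stages. As a result, the stability constant increases by an arbitrarily small amount at each stage.

The energy of the cloud is comparable to $\int\mu\,(T-v)$. We show that this integral and $\int\mu$ decay geometrically, while $T$ grows linearly. The limit is therefore an unbounded solution of finite energy.

Theorem~\ref{thm:plane} follows from Talenti's level-set inequality \cite{Talenti}. For Theorem~\ref{thm:below}, we use \eqref{eq:hzz} to find a continuous minimizer below $u$. We identify it with $u$ by a strong maximum principle in the style of Ancona \cite{Ancona} and Brezis and Ponce \cite{BP}.

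\subsection{Organization of the paper}

Section~\ref{sec2} contains the auxiliary lemmas. Theorems~\ref{thm:main} and~\ref{thm:dense} are proved in Section~\ref{sec3}, and Theorems~\ref{thm:plane} and~\ref{thm:below} in Section~\ref{sec4}.

\section{Auxiliary results}\label{sec2}

Except in Lemma~\ref{lem:smp}, we assume in this section that $n\ge3$ and that $\Omega$ is a bounded smooth domain.

\subsection{The profiles}

Take a smooth radial function which is positive on $\{1<|y|<2\}$ and zero elsewhere. Let $U$ be its Newtonian potential, normalized by $U(0)=1$. Then $U$ is smooth and superharmonic, and $U=1$ on $\ol{B_1}$. It is strictly decreasing in $|y|$ for $|y|>1$, and is a multiple of $|y|^{2-n}$ for $|y|\ge2$. Set
\[
 W(y)=(1+|y|^2)^{\frac{2-n}2},\qquad S_A=AU+W\quad(A\ge1).
\]
Then $0<W\le1$, $-\Delta W=n(n-2)W^{\frac{n+2}{n-2}}$, and $DU\cdot DW\ge0$. Hence
\begin{equation}\label{eq:profile}
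 \begin{gathered}
 0<S_A\le C(n)A(1+|y|)^{2-n},\qquad
 A|DU|\le|DS_A|\le C(n)A(1+|y|)^{1-n},\\
 -\Delta S_A\ge-\Delta W>0.
 \end{gathered}
\end{equation}
We also fix a function $\Theta\in C_c^\infty((-4,4))$ with
\begin{equation}\label{eq:bump}
 \Theta\ge0,\qquad \Theta'\le-1\ \hbox{ on }[-3,3].
\end{equation}
In particular, $\Theta\ge1$ on $[-3,2]$. Put $C_\Theta=\max(\Theta+|\Theta'|)$.

\begin{lemma}\label{lem:local}
There exist $\tau\in(0,1)$ and $C_P>0$, depending only on $n$, such that
\[
 \frac1{r^2}\Bigl(C_\Theta\int_{B_{(1+\tau)r}\setminus B_r}\xi^2-\int_{B_r}\xi^2\Bigr)
 \le C_P\int_{B_{2r}}|D\xi|^2
 \qquad\forall\,r>0,\ \xi\in H^1(B_{2r}).
\]
\end{lemma}

\begin{proof}
By scaling, let $r=1$. Choose $\tau$ with $2C_\Theta|B_{1+\tau}\setminus B_1|\le|B_1|$, and let $a$ be the mean of $\xi$ over $B_1$. Then
\[
 C_\Theta\int_{B_{1+\tau}\setminus B_1}\xi^2
 \le|B_1|a^2+2C_\Theta\int_{B_2}(\xi-a)^2.
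\]
The first term is at most $\int_{B_1}\xi^2$. The second is controlled by Poincar\'e's inequality.
\end{proof}

With this $\tau$, we define the dimensional constants
\begin{equation}\label{eq:Astar}
 A_*=\frac8{1-U((1+\tau)e_1)}\ge8,\qquad H=A_*+2.
\end{equation}

\subsection{Clouds of small balls}

\begin{lemma}\label{lem:packing}
Let $\omega\in C(\ol\Omega)$ be positive. For every small $\lambda>0$ there are finitely many points $x_i\in\Omega$ such that the balls $B_{s_i}(x_i)$, with $s_i=\lambda\omega(x_i)$, are pairwise disjoint and contained in $\Omega$. They can be chosen so that, as $\lambda\to0$,
\[
 3^{-n}\int_\Omega h-o(1)\le\sum_ih(x_i)|B_{s_i}|\le\int_\Omega h+o(1)
\]
for each nonnegative $h\in C(\ol\Omega)$. Moreover, given $\rho>0$, every ball of radius $\rho$ in $\Omega$ contains some $x_i$ when $\lambda$ is small.
\end{lemma}

\begin{proof}
Take a maximal disjoint family of such balls contained in $\Omega$. Suppose that $x\in\Omega$ has distance more than $\lambda\max\omega$ from $\partial\Omega$. By maximality, $B_{\lambda\omega(x)}(x)$ meets some $B_{s_i}(x_i)$. For small $\lambda$, the uniform continuity of $\omega$ then gives $|x-x_i|<3s_i$. So the balls $B_{3s_i}(x_i)$ cover $\Omega$ except for a boundary layer of width $O(\lambda)$. The assertions follow from this, from disjointness, and from the uniform continuity of $h$.
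\end{proof}

The next lemma says that form bounds on widely separated scales combine by a maximum, rather than by a sum.

\begin{lemma}\label{lem:scales}
Let $\theta>0$ and $V\in L^\infty(\Omega)$ satisfy $\int_\Omega V\xi^2\le\theta\int_\Omega|D\xi|^2$ on $H^1_0(\Omega)$. Suppose that $e_r\to0$ in $L^{n/2}(\Omega)$ as $r\to0$, and that $\mathcal E_r\subseteq\Omega$ are measurable sets with $|\mathcal E_r|\to0$. Then, for every $\theta'>\theta$ and all small $r$,
\[
 \int_\Omega(V+e_r)\xi^2+\theta\int_{\mathcal E_r}|D\xi|^2\le\theta'\int_\Omega|D\xi|^2
 \qquad\forall\,\xi\in H^1_0(\Omega).
\]
\end{lemma}

\begin{proof}
Otherwise, along a sequence $r\to0$, the inequality fails for some $\xi_r$ with $\|D\xi_r\|_{L^2}=1$ and $\xi_r\rightharpoonup\xi$ in $H^1_0(\Omega)$. By the theorems of Rellich and Sobolev,
\[
 \int_\Omega(V+e_r)\xi_r^2\longrightarrow\int_\Omega V\xi^2\le\theta\|D\xi\|_{L^2}^2.
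\]
Since $|\mathcal E_r|\to0$, we also have $\mathbf 1_{\Omega\setminus\mathcal E_r}D\xi_r\rightharpoonup D\xi$ in $L^2$. Thus
\[
 \limsup_{r\to0}\int_{\mathcal E_r}|D\xi_r|^2\le1-\|D\xi\|_{L^2}^2.
\]
Together, these give $\theta'\le\theta$, a contradiction.
\end{proof}

\subsection{A strong maximum principle}

The following lemma holds in every dimension. It requires no growth condition on $f$.

\begin{lemma}\label{lem:smp}
Let $f\in C^1(\RR)$ and $m\in\RR$, and let $u,w\in H^1(B_1)$ satisfy $m\le w\le u$. Suppose that
\begin{equation}\label{eq:smp}
 \int_{B_1}D(u-w)\cdot D\varphi\ge\int_{B_1}\bigl(f(u)-f(w)\bigr)\varphi
\end{equation}
for every nonnegative $\varphi\in H^1_0(B_1)\cap L^\infty(B_1)$ which vanishes a.e.\ on $\{u>N\}$ for some $N$. Then either $w=u$ a.e.\ or $w<u$ a.e.
\end{lemma}

\begin{proof}
Put $d=u-w$. For $\eta\in C_c^\infty(B_1)$ and $N>m$, set $\zeta=\eta\min\{1,(N-u)_+\}$, and let $\ell$ be the Lipschitz constant of $f$ on $[m,N]$. Taking $\varphi=\zeta^2/(d+\varepsilon)$ in \eqref{eq:smp} and using Young's inequality, we obtain
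\[
 \int_{B_1}\frac{\zeta^2|Dd|^2}{(d+\varepsilon)^2}\le4\int_{B_1}|D\zeta|^2+2\ell\int_{B_1}\zeta^2.
\]
Hence $\zeta|Dd|/d\in L^2(\{d>0\})$. As $\varepsilon\downarrow0$, the functions $h_\varepsilon=d/(d+\varepsilon)$ converge boundedly to $h=\mathbf 1_{\{d>0\}}$. Since $Dd=0$ a.e.\ on $\{d=0\}$, dominated convergence gives
\[
 \zeta Dh_\varepsilon=\frac{\varepsilon\zeta\,Dd}{(d+\varepsilon)^2}\longrightarrow0\quad\hbox{in }L^2.
\]
Therefore $D(\zeta h)=hD\zeta$. As $N\to\infty$, we have $\zeta\to\eta$ in $H^1$, so $D(\eta h)=hD\eta$. Since $\eta$ is arbitrary, $h$ is constant.
\end{proof}

\section{Construction of singular stable solutions}\label{sec3}

In this section, $n\ge3$ and $\Omega$ is a bounded smooth domain. We fix $\delta\in(0,1]$ and $\theta_0\in(0,1)$. For $g\in C^\infty(\RR)$, set
\[
 g^\sharp(t)=\max_{|s|\le\delta}g'(t+s).
\]
This is a locally Lipschitz function, and $(g_1+g_2)^\sharp\le g_1^\sharp+g_2^\sharp$. We call a pair $(v,g)\in C^2(\ol\Omega)\times C^\infty(\RR)$ \emph{$\theta$-admissible} if its \emph{defect}
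\[
 \mu=-\Delta v-g(v)
\]
is positive on $\ol\Omega$, and if
\[
 \int_\Omega g^\sharp(v)\xi^2\le\theta\int_\Omega|D\xi|^2\qquad\forall\,\xi\in H^1_0(\Omega).
\]

\subsection{One stage of the iteration}

\begin{proposition}\label{prop:step}
There exist $c_1,c_2\in(0,1)$ and $C_1>0$, depending only on $n$ and $\theta_0$, with the following property. Let $\theta'>\theta\ge\theta_0$ and $\rho>0$. Let $(v,g)$ be $\theta$-admissible with defect $\mu$, let $G$ be a primitive of $g$, and let $T\ge\max v+A_*$. Put
\[
 M=\int_\Omega\mu,\qquad L=\int_\Omega\mu\,(T-v).
\]
Then there are nonnegative functions $\psi\in C_c^\infty(\Omega)$ and $b\in C_c^\infty((T-4,T+4))$, with $b\not\equiv0$, such that
\[
 \tilde v=v+\psi,\qquad\tilde g=g+b,\qquad\tilde G=G+\beta,\qquad\beta(t)=\int_{-\infty}^tb,
\]
satisfy the following.
\begin{enumerate}
\item[(i)] The pair $(\tilde v,\tilde g)$ is $\theta'$-admissible, and $\tilde v\le T+2$. Every ball of radius $\rho$ in $\Omega$ contains a point where $\tilde v>T$.
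\item[(ii)] The defect $\tilde\mu$ of $(\tilde v,\tilde g)$ satisfies
\[
 \int_\Omega\tilde\mu<M-c_1\frac{M^2}L,\qquad
 \int_\Omega\tilde\mu\,(T+H-\tilde v)<(1-c_2)L+HM.
\]
\item[(iii)] We have $\|D\psi\|_{L^2}^2\le C_1L$ and
\[
 \int_\Omega\max_{|s|\le\delta}\sum_{k=0}^2\bigl|\tilde G^{(k)}(\tilde v+s)-G^{(k)}(v+s)\bigr|<C_1M.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The functions $\psi$ and $b$ depend on a parameter $r>0$, and we show that all assertions hold for small $r$. The symbols $o(1)$ and $O(\cdot)$ refer to $r\to0$ and may depend on all the data. The constants $c,C$ depend only on $n$.

\medskip
\emph{Step 1: Definition of $\psi$ and $b$.}
Fix $\chi\in C_c^\infty(B_1)$ with $0\le\chi\le1$ and $\chi=1$ on $B_{1/2}$. Let $K=K(n)$ be the constant chosen in Step~2, and set $A=T-v\ge A_*$. We apply Lemma~\ref{lem:packing} with $\lambda=r^{(n-2)/n}$ and $\omega=(KA/\mu)^{1/n}$. Writing $A_i=A(x_i)$, we obtain disjoint balls $B_{s_i}(x_i)\subseteq\Omega$, $1\le i\le N$, with
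\begin{equation}\label{eq:radii}
 s_i^n=\frac{KA_ir^{n-2}}{\mu(x_i)}.
\end{equation}
In particular, $s_i\to0$ and $r/s_i\to0$, uniformly in $i$. By \eqref{eq:radii} and Lemma~\ref{lem:packing} with $h=\mu/A$ and $h=\mu A$, for small $r$,
\begin{equation}\label{eq:count}
 c\,\frac{M^2}L\le c\int_\Omega\frac\mu A\le r^{n-2}N\le CM,
 \qquad cL\le r^{n-2}\sum_iA_i^2\le CL.
\end{equation}
The first inequality here is the Cauchy--Schwarz inequality. Define
\[
 \psi(x)=\sum_i\chi\Bigl(\frac{x-x_i}{s_i}\Bigr)S_{A_i}\Bigl(\frac{x-x_i}r\Bigr),
 \qquad b(t)=\frac\kappa{r^2}\,\Theta(t-T),
\]
where
\begin{equation}\label{eq:kappa}
 \kappa=\min\Bigl\{\frac{\theta_0}{C_P},\ \frac1{2C_\Theta}\min_{\ol{B_2}}(-\Delta W)\Bigr\}.
\end{equation}

The function $\psi$ is bounded independently of $r$. By \eqref{eq:profile} and \eqref{eq:count},
\[
 \int_\Omega\psi\le C\sum_iA_ir^{n-2}s_i^2=o(1).
\]
Hence, for every locally Lipschitz function $\Phi$ independent of $r$ and every $p<\infty$,
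\begin{equation}\label{eq:small}
 \max_{|s|\le\delta}|\Phi(\tilde v+s)-\Phi(v+s)|=O(\psi),\qquad\|\psi\|_{L^p}=o(1).
\end{equation}

In $B_{s_i}(x_i)$ we write $y=(x-x_i)/r$. For small $r$ we have $4r<s_i$ and $|v-(T-A_i)|\le1$ in this ball. It follows that $\tilde v\le T+2$ in $\Omega$. Also $\tilde v(x_i)=T+1$, so Lemma~\ref{lem:packing} gives the last assertion of (i).

If $|y|\le1$, then $U(y)=1$ and $\tilde v-T\in[-1,2]$. By \eqref{eq:bump},
\begin{equation}\label{eq:top}
 b(\tilde v)\ge\kappa r^{-2},\qquad b^\sharp(\tilde v)\le-\kappa r^{-2}\qquad\hbox{in }B_r(x_i).
\end{equation}
If $|y|\ge1+\tau$, then \eqref{eq:Astar} gives
\[
 \tilde v\le T+2-A_i\bigl(1-U((1+\tau)e_1)\bigr)\le T-6.
\]
Outside all the balls, $\tilde v=v\le T-8$. Consequently, for $|s|\le\delta$,
\begin{equation}\label{eq:outside}
 \beta(\tilde v+s)=b(\tilde v+s)=b'(\tilde v+s)=0\qquad\hbox{outside }\bigcup_iB_{(1+\tau)r}(x_i).
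\end{equation}
Finally, by \eqref{eq:count}, the set $\mathcal E_r=\bigcup_iB_{2r}(x_i)$ satisfies
\begin{equation}\label{eq:volume}
 |\mathcal E_r|\le CMr^2.
\end{equation}

\medskip
\emph{Step 2: The new defect is positive.}
We have
\begin{equation}\label{eq:defect}
 \tilde\mu=\mu-\Delta\psi-\bigl(g(\tilde v)-g(v)\bigr)-b(\tilde v).
\end{equation}
Outside the balls $B_{s_i}(x_i)$, this equals $\mu$. In $B_{s_i}(x_i)$, the derivatives of the cutoff are supported where $|x-x_i|\ge s_i/2$. Thus \eqref{eq:profile} and \eqref{eq:radii} give
\[
 -\Delta\psi\ge-C_0A_ir^{n-2}s_i^{-n}=-\frac{C_0}K\mu(x_i),
\]
where $C_0$ depends only on $n$ and not on $K$. We choose $K=4C_0$. Then $-\Delta\psi\ge-\mu/2$ in the whole ball when $r$ is small.

By \eqref{eq:profile} and \eqref{eq:small}, there is $R\ge2$, independent of $r$, such that $|g(\tilde v)-g(v)|\le\frac14\min\mu$ whenever $|y|\ge R$. At such points $b(\tilde v)=0$, and so $\tilde\mu\ge\mu/4$.

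If $|y|\le R$ and $r$ is small, the cutoff equals one. By \eqref{eq:profile}, \eqref{eq:kappa}, and \eqref{eq:outside},
\[
 -\Delta\psi-b(\tilde v)\ge r^{-2}\bigl(-\Delta W(y)-\kappa C_\Theta\mathbf 1_{B_2}(y)\bigr)
 \ge\frac1{2r^2}\min_{\ol{B_R}}(-\Delta W).
\]
This tends to $+\infty$, while $g(\tilde v)-g(v)$ stays bounded. Hence $\tilde\mu>0$ on $\ol\Omega$.

\medskip
\emph{Step 3: Stability.}
By \eqref{eq:top} and \eqref{eq:outside},
\[
 b^\sharp(\tilde v)\le\frac\kappa{r^2}\sum_i
 \Bigl(C_\Theta\mathbf 1_{B_{(1+\tau)r}(x_i)\setminus B_r(x_i)}-\mathbf 1_{B_r(x_i)}\Bigr).
\]
We apply Lemma~\ref{lem:local} in each of the disjoint balls $B_{2r}(x_i)$. Since $\kappa C_P\le\theta$, we obtain
\[
 \int_\Omega\tilde g^\sharp(\tilde v)\xi^2
 \le\int_\Omega g^\sharp(\tilde v)\xi^2+\theta\int_{\mathcal E_r}|D\xi|^2
 \qquad\forall\,\xi\in H^1_0(\Omega).
\]
By \eqref{eq:small}, $g^\sharp(\tilde v)\to g^\sharp(v)$ in $L^{n/2}$. By \eqref{eq:volume}, $|\mathcal E_r|\to0$. Lemma~\ref{lem:scales} now shows that $(\tilde v,\tilde g)$ is $\theta'$-admissible for small $r$. This proves (i).

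\medskip
\emph{Step 4: Integral estimates.}
By \eqref{eq:profile}, we have $|D\psi|\le CA_ir^{-1}(1+|y|)^{1-n}$ in $B_{s_i}(x_i)$, and $|D\psi|\ge A_ir^{-1}|DU(y)|$ in $B_{2r}(x_i)$. Since $n\ge3$, the function $(1+|y|)^{2-2n}$ is integrable. Thus \eqref{eq:count} gives
\begin{equation}\label{eq:energy}
 cL\le\|D\psi\|_{L^2}^2\le CL.
\end{equation}

Integrating \eqref{eq:defect} and using \eqref{eq:small}, \eqref{eq:top}, and \eqref{eq:count}, we get
\[
 \int_\Omega\tilde\mu=M-\int_\Omega b(\tilde v)+o(1)\le M-c\kappa\frac{M^2}L+o(1).
\]
This is the first estimate in (ii). Next, $T+2-\tilde v=A+2-\psi$ is nonnegative and bounded, and $b\ge0$. Hence
\begin{align*}
 \int_\Omega\tilde\mu\,(T+2-\tilde v)
 &\le\int_\Omega(\mu-\Delta\psi)(A+2-\psi)+o(1)\\
 &=L+2M-\|D\psi\|_{L^2}^2+\int_\Omega\psi\,(\Delta v-\mu)+o(1).
\end{align*}
The last integral is $o(1)$. Adding $A_*\int_\Omega\tilde\mu\le A_*M$ and using \eqref{eq:energy}, we obtain the second estimate in (ii).

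The first bound in (iii) is contained in \eqref{eq:energy}. For the second, write
\[
 \tilde G^{(k)}(\tilde v+s)-G^{(k)}(v+s)
 =\bigl[G^{(k)}(\tilde v+s)-G^{(k)}(v+s)\bigr]+\beta^{(k)}(\tilde v+s).
\]
By \eqref{eq:small}, the bracket contributes $o(1)$. By \eqref{eq:outside}, the last term is bounded in absolute value by $8C_\Theta\kappa r^{-2}\mathbf 1_{\mathcal E_r}$. The bound now follows from \eqref{eq:volume}.
\end{proof}

\subsection{Passage to the limit}

\begin{proposition}\label{prop:limit}
Let $(v_0,f_0)$ be $\theta_0$-admissible with defect $\mu_0$. Let $\theta\in(\theta_0,1)$, $\varepsilon>0$, and $T_0\ge\max\{15,\max v_0+A_*\}$. Then there exist $f\in C^\infty(\RR)$ and $u\in v_0+H^1_0(\Omega)$ which satisfy \textup{(i)--(iii)} of Theorem~\ref{thm:main}. Moreover, $f-f_0$ is entire and positive,
\[
 |f-f_0|+|f'-f_0'|\le\varepsilon\quad\hbox{on }(-\infty,T_0-4],
\]
and
\begin{equation}\label{eq:distance}
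 u\ge v_0,\qquad\|D(u-v_0)\|_{L^2}^2\le C(n,\theta_0)\int_\Omega\mu_0\,(T_0-v_0).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: The iteration.}
Choose $\theta_0<\theta_1<\dots<\theta$ and put $T_j=T_0+jH$. Suppose that $(v_j,f_j)$ is $\theta_j$-admissible with defect $\mu_j$, that $F_j'=f_j$, and that $\max v_j+A_*\le T_j$. Set
\[
 M_j=\int_\Omega\mu_j,\qquad L_j=\int_\Omega\mu_j\,(T_j-v_j).
\]
Apply Proposition~\ref{prop:step} with $T=T_j$, $\rho=2^{-j}$, and some $\theta'\in(\theta_j,\theta_{j+1})$. Let $\psi_j,b_j,\beta_j$ be the resulting functions. Put $v_{j+1}=v_j+\psi_j$. Then $v_{j+1}\le T_j+2=T_{j+1}-A_*$.

To make the nonlinearity analytic, let $\Gamma_\sigma(z)=(\sigma\sqrt\pi)^{-1}e^{-z^2/\sigma^2}$ and set
\[
 F_{j+1}=F_j+\beta_j*\Gamma_\sigma,\qquad f_{j+1}=F_{j+1}'=f_j+b_j*\Gamma_\sigma.
\]
The function $b_j*\Gamma_\sigma$ is entire and positive on $\RR$. As $\sigma\to0$, we have $\beta_j*\Gamma_\sigma\to\beta_j$ uniformly on $\RR$, together with two derivatives. Also $b_j*\Gamma_\sigma\to0$ uniformly on the complex disc $\{|z|\le T_j/3\}$. Indeed, if $z$ lies in this disc and $t\ge T_j-4$, then $|\operatorname{Re}z-t|\ge|\operatorname{Im}z|+1$, and so $|\Gamma_\sigma(z-t)|\le\sigma^{-1}e^{-1/\sigma^2}$.

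We can therefore fix $\sigma=\sigma_j$ so small that $(v_{j+1},f_{j+1})$ is $\theta_{j+1}$-admissible, that the strict inequalities in Proposition~\ref{prop:step}(ii) and (iii) remain true, and that
\begin{equation}\label{eq:mollify}
 \sum_{k=0}^2\|(\beta_j*\Gamma_{\sigma_j}-\beta_j)^{(k)}\|_{L^\infty(\RR)}
 +\max_{|z|\le T_j/3}|(b_j*\Gamma_{\sigma_j})(z)|\le2^{-j-1}\varepsilon.
\end{equation}
This completes the induction.

Since $\beta_j=0$ on $(-\infty,T_j-4]$, it follows from \eqref{eq:mollify} that $F_j$ converges in $C^2_{\loc}(\RR)$ to a function $F$. It also follows that $f=F'$ has the stated properties. (If the convolution is omitted, then $f=f_0$ on $(-\infty,T_0-4]$, and the rest of the proof is unchanged.)

\medskip
\emph{Step 2: Decay of the defect.}
Put $\Lambda=(H+1)^2/(2c_1c_2)$ and $Z_j=L_j+\Lambda M_j$. By Proposition~\ref{prop:step}(ii),
\[
 Z_{j+1}\le Z_j-c_2L_j+HM_j-\Lambda c_1\frac{M_j^2}{L_j}.
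\]
The arithmetic-geometric mean inequality gives $\frac{c_2}2L_j+\Lambda c_1M_j^2/L_j\ge(H+1)M_j$. Therefore
\[
 Z_{j+1}\le Z_j-\frac{c_2}2L_j-M_j\le qZ_j,\qquad q=1-\min\Bigl\{\frac{c_2}2,\frac1\Lambda\Bigr\}<1.
\]
Since $M_0\le L_0$, we conclude that
\begin{equation}\label{eq:decay}
 L_j+M_j\le C(n,\theta_0)\,q^jL_0.
\end{equation}

\medskip
\emph{Step 3: The limit.}
By \eqref{eq:decay} and Proposition~\ref{prop:step}(iii), we have $\sum_j\|D\psi_j\|_{L^2}\le C(n,\theta_0)L_0^{1/2}$. Thus $v_j$ increases a.e., and converges in $H^1(\Omega)$, to a function $u\in v_0+H^1_0(\Omega)$ which satisfies \eqref{eq:distance}. Every ball of radius $2^{-j}$ in $\Omega$ contains a nonempty open set on which $u\ge v_{j+1}>T_j$. This proves (iii) of Theorem~\ref{thm:main}.

The integrals in Proposition~\ref{prop:step}(iii) are summable in $j$ by \eqref{eq:decay}. Summing their integrands, we find $\Psi\in L^1(\Omega)$ such that
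\[
 |F_j^{(k)}(v_j+s)|\le\Psi\qquad\hbox{for all }j\ge0,\ |s|\le\delta,\ k=0,1,2.
\]
Since $u$ is finite a.e.\ and $F_j\to F$ in $C^2_{\loc}(\RR)$, the same bound holds for $F^{(k)}(u+s)$. In particular, $F(u),f(u),f'(u)\in L^1(\Omega)$. By dominated convergence, $f_j(v_j)\to f(u)$ and $f_j^\sharp(v_j)\to f^\sharp(u)$ in $L^1(\Omega)$. Moreover, $\mu_j\to0$ in $L^1(\Omega)$ by \eqref{eq:decay}. Hence, for every $\varphi\in H^1_0(\Omega)\cap L^\infty(\Omega)$,
\begin{equation}\label{eq:limit}
 \int_\Omega Du\cdot D\varphi=\int_\Omega f(u)\varphi,
 \qquad\int_\Omega f^\sharp(u)\varphi^2\le\theta\int_\Omega|D\varphi|^2.
\end{equation}
As $f'\le f^\sharp$, this proves (i).

If $\|\varphi\|_{L^\infty}\le\delta$, then $F(u+\varphi)\in L^1(\Omega)$, and Taylor's formula gives
\[
 F(u+\varphi)\le F(u)+f(u)\varphi+\tfrac12f^\sharp(u)\varphi^2.
\]
Together with \eqref{eq:limit}, this proves (ii).
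\end{proof}

\subsection{Proofs of the existence theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Replacing $u$ by $\delta u$ and $f$ by $\delta f(\cdot/\delta)$ shows that it suffices to treat $\delta=1$. Let $f_0\equiv1$, and let $v_0\ge0$ solve $-\Delta v_0=2$ in $\Omega$ with $v_0=0$ on $\partial\Omega$. The defect is $1$ and $f_0^\sharp\equiv0$. So $(v_0,f_0)$ is $\theta_0$-admissible with $\theta_0=\theta/2$, and Proposition~\ref{prop:limit} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Since the first eigenvalue is positive and $f_0'(v)$ is bounded, there exist $\gamma>0$ and $\theta_0\in(0,1)$ such that
\[
 \int_\Omega\bigl(f_0'(v)+\gamma\bigr)\xi^2\le\theta_0\int_\Omega|D\xi|^2\qquad\forall\,\xi\in H^1_0(\Omega).
\]
Let $\zeta\in C^2(\ol\Omega)$ solve $-\Delta\zeta-f_0'(v)\zeta=1$ with $\zeta=0$ on $\partial\Omega$. By the maximum principle, $\zeta\ge0$. Set $v_0=v+t\zeta$ with $t>0$. The defect of $(v_0,f_0)$ is $t+O(t^2)$. If $\delta$ and $t$ are small, then $f_0^\sharp(v_0)\le f_0'(v)+\gamma$, so the pair is $\theta_0$-admissible.

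Apply Proposition~\ref{prop:limit} with a large $T_0\ge4+1/\varepsilon$ which is independent of $t$. By \eqref{eq:distance}, $\|D(u-v)\|_{L^2}=O(\sqrt t)$. It remains to take $t$ small.
\end{proof}

\section{Regularity of weak solutions}\label{sec4}

By a standard approximation, a weak solution can be tested with any bounded $H^1_0$ function on a ball where $u\in H^1$ and $f(u)\in L^1$. We use this without further comment.

\subsection{Dimension two}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
Every point of $\Omega$ is the center of a disc $B\Subset\Omega$ such that the trace of $u$ belongs to $H^1(\partial B)$. This trace is bounded by some constant $k$. We show that $u$ is bounded above in $B$. The lower bound follows by considering $-u$. Set
\[
 V(t)=|B\cap\{u>t\}|,\qquad Q(t)=\int_{B\cap\{u>t\}}|f(u)|,
\]
and suppose, for contradiction, that $V(t)>0$ for all $t$.

Let $t>k$ and $h>0$, and put $\mathcal A=B\cap\{t<u\le t+h\}$. Testing with $\min\{(u-t)_+,h\}\in H^1_0(B)$ gives $\int_{\mathcal A}|Du|^2\le hQ(t)$. By the coarea formula and the isoperimetric inequality,
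\[
 4\pi h^2V(t+h)\le\Bigl(\int_{\mathcal A}|Du|\Bigr)^2\le\bigl(V(t)-V(t+h)\bigr)hQ(t).
\]
Letting $h\downarrow0$, we obtain Talenti's inequality
\begin{equation}\label{eq:talenti}
 4\pi V(t)\le|V'(t)|\,Q(t)\qquad\hbox{for a.e. }t>k.
\end{equation}

Put $a=|f'||V'|$. Since $\int_t^\infty a\le\int_{B\cap\{u>t\}}|f'(u)|$ and $f'(u)\in L^1(B)$, there is $t_0>k$ with $\int_{t_0}^\infty a\le2\pi$. For $t\ge t_0$, Fubini's theorem and \eqref{eq:talenti} yield
\[
 Q(t)\le|f(t)|V(t)+\int_t^\infty|f'|V
 \le|f(t)|V(t)+\frac1{4\pi}\int_t^\infty aQ
 \le|f(t)|V(t)+\frac12Q(t).
\]
Hence $Q\le2|f|V$, and \eqref{eq:talenti} gives
\begin{equation}\label{eq:lower}
 |f||V'|\ge2\pi\qquad\hbox{a.e. in }(t_0,\infty).
\end{equation}
Multiplying by $|f'|$, we get $|f'|\le a|f|/(2\pi)$. By Gronwall's lemma, $f$ is bounded on $(t_0,\infty)$. Then \eqref{eq:lower} bounds $|V'|$ below by a positive constant on a half-line. This is impossible, because $V$ is monotone and bounded.

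Thus $u$ is locally bounded, and elliptic regularity gives $u\in C^2(\Omega)$.
\end{proof}

\subsection{Minimizers from below}

\begin{proof}[Proof of Theorem~\ref{thm:below}]
\emph{Step 1: Reductions.}
Put $m'=\essinf u$. Subtract from $F$ a nonnegative $C^2$ function which vanishes on $[m',\infty)$, chosen so that the new $F$ satisfies $F'(m)=F''(m)=0$. This changes neither $E(u)$ nor the equation for $u$, and it preserves \eqref{eq:below}. After redefining $F$ on $(-\infty,m]$ and adding a constant, we may assume that $F=0$ there.

By hypothesis, there is an affine function $\ell$ with $f\ge\ell$ on $[m,\infty)$. For integers $k>m$, choose smooth functions $0\le\chi_k\le1$ which equal $1$ on $(-\infty,k]$ and $0$ on $[k+1,\infty)$. Set
\[
 f_k=\chi_kf+(1-\chi_k)\ell\le f,\qquad F_k(t)=\int_m^tf_k.
\]
For $m\le t\le u(x)$ we have
\[
 -C(1+t^2)\le F_k(t)\le F(t)\le F(u(x))+C\bigl(1+u(x)^2\bigr),
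\]
with $C$ independent of $k$. Hence there is $\Psi\in L^1(B_1)$ such that
\begin{equation}\label{eq:dominate}
 |F_k(t)|+|F(t)|\le\Psi(x)\qquad\hbox{for all }k\hbox{ and all }t\le u(x).
\end{equation}

We claim that
\begin{equation}\label{eq:allbelow}
 E(u)\le E(w)\qquad\hbox{for all }w\in u+H^1_0(B_1)\hbox{ with }w\le u.
\end{equation}
Indeed, replacing $w$ by $\max\{w,m\}$ does not increase $E(w)$. We then apply \eqref{eq:below} with $\varphi=\min\{u-w,j\}$ and let $j\to\infty$, using \eqref{eq:dominate}.

\medskip
\emph{Step 2: A continuous minimizer below $u$.}
Fix $B=B_R$ with $R<1$. The function $\hat f_k(x,t)=f_k(\min\{t,u(x)\})$ is bounded in absolute value by $C_k(1+|u(x)|)$. So the functional
\[
 w\longmapsto\int_B\Bigl(\frac12|Dw|^2-\int_m^{w}\hat f_k(x,t)\,dt\Bigr)dx
\]
has a minimizer $w_k$ in $u+H^1_0(B)$, and $-\Delta w_k=\hat f_k(x,w_k)$. We have $-\Delta u\ge f_k(u)\in L^2(B)$, and $f_k=0$ on $(-\infty,m]$. Testing with $(w_k-u)_+$ and $(m-w_k)_+$ therefore gives $m\le w_k\le u$.

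It follows that $-\Delta w_k=f_k(w_k)$, and that $w_k$ minimizes
\[
 E_k(w)=\int_B\Bigl(\frac12|Dw|^2-F_k(w)\Bigr)
\]
among the functions $w\le u$ in $u+H^1_0(B)$. Since $f_k$ is $C^1$ and grows at most linearly, $w_k\in C^2(B)$. Comparing $w_k$ with $w_k-t|\xi|$, for $\xi\in C_c^\infty(B)$ and $t\downarrow0$, shows that $w_k$ is stable.

By \eqref{eq:dominate} and $E_k(w_k)\le E_k(u)$, the sequence $w_k$ is bounded in $H^1(B)$. Along a subsequence, it converges weakly and a.e.\ to some $w\in u+H^1_0(B)$ with $m\le w\le u$. By \eqref{eq:hzz} and scaling, $w$ is continuous in $B$. Extend $w$ by $u$ to $B_1$. Lower semicontinuity and dominated convergence give $E(w)\le E(u)$.

\medskip
\emph{Step 3: Identification of the limit.}
Let $\varphi\in H^1_0(B_1)\cap L^\infty(B_1)$ be nonnegative and vanish a.e.\ on $\{u>N\}$ for some $N$. By \eqref{eq:allbelow}, we have $E(w-t\varphi)\ge E(u)\ge E(w)$ for $t>0$. Since $w$ is bounded on $\{\varphi>0\}$, we may differentiate at $t=0$ to get
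\[
 \int_{B_1}Dw\cdot D\varphi\le\int_{B_1}f(w)\varphi.
\]
Subtracting this from the equation for $u$ gives \eqref{eq:smp}. Since $w=u$ in $B_1\setminus B$, Lemma~\ref{lem:smp} shows that $w=u$ in $B_1$.

As $R<1$ was arbitrary, $u$ is continuous in $B_1$, and hence classical. Taking $\varphi=t|\xi|$ in \eqref{eq:below} and letting $t\downarrow0$ shows that $u$ is stable. Therefore \eqref{eq:hzz} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ancona}
A.~Ancona, \emph{Une propri\'et\'e d'invariance des ensembles absorbants par perturbation d'un op\'erateur elliptique}, Comm. Partial Differential Equations \textbf{4} (1979), 321--337.

\bibitem{BP}
H.~Brezis and A.~C.~Ponce, \emph{Remarks on the strong maximum principle}, Differential Integral Equations \textbf{16} (2003), 1--12.

\bibitem{BV}
H.~Brezis and J.~L.~V\'azquez, \emph{Blow-up solutions of some nonlinear elliptic problems}, Rev. Mat. Univ. Complut. Madrid \textbf{10} (1997), 443--469.

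\bibitem{Cabre}
X.~Cabr\'e, \emph{Stable solutions to reaction-diffusion elliptic problems}, arXiv:2603.03161.

\bibitem{CFRS}
X.~Cabr\'e, A.~Figalli, X.~Ros-Oton, and J.~Serra, \emph{Stable solutions to semilinear elliptic equations are smooth up to dimension 9}, Acta Math. \textbf{224} (2020), 187--252.

\bibitem{ChenLin}
C.-C.~Chen and C.-S.~Lin, \emph{Existence of positive weak solutions with a prescribed singular set of semilinear elliptic equations}, J. Geom. Anal. \textbf{9} (1999), 221--246.

\bibitem{CM}
D.~Cioranescu and F.~Murat, \emph{Un terme \'etrange venu d'ailleurs}, Nonlinear Partial Differential Equations and Their Applications, Coll\`ege de France Seminar, Vol.~II, Pitman, 1982, 98--138.

\bibitem{Dupaigne}
L.~Dupaigne, \emph{Stable Solutions of Elliptic Partial Differential Equations}, Chapman \& Hall/CRC, 2011.

\bibitem{FF}
A.~Figalli and F.~Franceschini, \emph{Stable semilinear elliptic equations: $\varepsilon$-regularity \`a la Brezis and dimensional bounds for the singular set}, arXiv:2606.21546.

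\bibitem{HZZ}
L.-H.~Huang, Y.~Zhou, and W.~Zou, \emph{Interior regularity for stable solutions of semilinear elliptic equations with sign-changing nonlinearities}, arXiv:2610.21641.

\bibitem{KT}
J.~Kristensen and A.~Taheri, \emph{Partial regularity of strong local minimizers in the multi-dimensional calculus of variations}, Arch. Ration. Mech. Anal. \textbf{170} (2003), 63--89.

\bibitem{MS}
S.~M\"uller and V.~\v Sver\'ak, \emph{Convex integration for Lipschitz mappings and counterexamples to regularity}, Ann. of Math. \textbf{157} (2003), 715--742.

\bibitem{Nash}
J.~Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. \textbf{60} (1954), 383--396.

\bibitem{Pacard}
F.~Pacard, \emph{Existence and convergence of positive weak solutions of $-\Delta u=u^{n/(n-2)}$ in bounded domains of $\RR^n$, $n\ge3$}, Calc. Var. Partial Differential Equations \textbf{1} (1993), 243--265.

\bibitem{PZZ}
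F.~Peng, Y.~R.-Y.~Zhang, and Y.~Zhou, \emph{Interior H\"older regularity for stable solutions to semilinear elliptic equations up to dimension 5}, arXiv:2204.06345.

\bibitem{Riviere}
T.~Rivi\`ere, \emph{Everywhere discontinuous harmonic maps into spheres}, Acta Math. \textbf{175} (1995), 197--226.

\bibitem{Talenti}
G.~Talenti, \emph{Elliptic equations and rearrangements}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{3} (1976), 697--718.

\bibitem{Villegas}
S.~Villegas, \emph{Lack of interior $L^q$ bounds for stable solutions to elliptic equations}, arXiv:2603.20427.

\end{thebibliography}

\end{document}
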